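\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Cubulated hyperbolic groups are $\CAT(-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Gromov hyperbolic $\CAT(0)$ cube complex of bounded degree. We enlarge $X$, equivariantly and by a bounded amount, to a cube complex that carries a piecewise hyperbolic $\CAT(-1)$ metric.

It follows that a hyperbolic group that acts geometrically on a $\CAT(0)$ cube complex also acts geometrically on a $\CAT(-1)$ space. In particular, all finitely presented $C'(1/6)$ groups and all hyperbolic free-by-cyclic groups are $\CAT(-1)$.
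\end{abstract}

\maketitle

\section{Introduction and main theorem}

\subsection{Hyperbolic groups and $\CAT(-1)$ spaces}

An isometric action is {\it geometric} if it is proper and cocompact. A group is {\it $\CAT(-1)$} if it acts geometrically on a proper $\CAT(-1)$ space, and it is {\it cubulated} if it acts geometrically, by automorphisms, on a $\CAT(0)$ cube complex.

Every $\CAT(-1)$ group is hyperbolic. The question of which hyperbolic groups are $\CAT(-1)$ goes back to Gromov \cite{G1,G2}. A basic case is that of a group which already acts on a space of non-positive curvature, and among such hyperbolic groups the cubulated ones are especially plentiful. In this paper we answer the question for all cubulated hyperbolic groups.

Several special cases are known. Gromov \cite{G1} treated cube complexes whose links have no empty squares, a condition that we recall below. Moussong \cite{Mo} proved that hyperbolic Coxeter groups are $\CAT(-1)$. Brown \cite{B1} did so for hyperbolic limit groups and for hyperbolic graphs of free groups with cyclic edge groups. Following a suggestion of Gromov, he also treated groups satisfying a {\it uniform} $C'(1/6)$ condition, and hence random groups at density less than $1/12$ \cite{B2}. In another direction, Douba, Fl\'echelles, Weisman and Zhu \cite{DFWZ} showed that cubulated hyperbolic groups admit Anosov representations. The associated symmetric spaces have higher rank, so this does not give a $\CAT(-1)$ action. To our knowledge the question was open for cubulated groups, and already for general $C'(1/6)$ groups.

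One should not expect to succeed by only changing the metric on a given complex. Brady and Crisp \cite{BC} found a hyperbolic group that acts geometrically on a $2$-dimensional $\CAT(0)$ complex but on no $2$-dimensional $\CAT(-1)$ complex.

\subsection{Sliding walls and a small warping}

We will check curvature by the following criteria, which are due to Gromov. See \cite[II.5.2, II.5.4, II.5.18]{BH}.

\begin{thm}[Link conditions]\label{link}\leavevmode
\begin{enumerate}
\item A simply connected complex of compact convex hyperbolic polytopes, of finitely many isometry types, is $\CAT(-1)$ if the link of each vertex is $\CAT(1)$.
\item If a finite complex of spherical simplices is not $\CAT(1)$, but the link of each vertex is, then it contains an isometrically embedded circle of length less than $2\pi$.
\item A finite flag complex of spherical simplices with all edges of length $\pi/2$ is $\CAT(1)$.
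\end{enumerate}
\end{thm}

An {\it empty square} in a simplicial complex is a cycle of four edges in which neither pair of opposite vertices is joined by an edge. If the cubes of a $\CAT(0)$ cube complex are replaced by regular hyperbolic cubes, then each empty square in a link becomes shorter than $2\pi$, and the link condition fails. Hyperbolicity of the complex does not exclude empty squares.

Our strategy has a loose analogue in the work of Fujiwara and Shioya \cite{FS}. Starting from a graph manifold $M$ of non-positive curvature, they obtain a negatively curved metric with a cusp on $\R\times M$. A fixed metric on $M$ does not serve their purpose, so they let the tori along which the pieces are glued slide as the new coordinate $r$ varies. They then use a warping factor $1+e^r$. It hardly changes distances in the cusp, but it makes the curvature of the remaining flat planes strictly negative.

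We work with cube complexes. In this analogy the hyperplanes take the place of the gluing tori, and we add directions in which each of them slides a bounded distance past its neighbors. A function close to $1$ takes the place of the warping factor. The curvature computations of \cite{FS} concern smooth metrics and are not used here. Their role is played by Theorem \ref{perturb}.

\subsection{Hyperbolic cube complexes}

A cube complex has {\it bounded degree} if there is a uniform bound on the number of edges at a vertex. Our main result is the following.

\begin{thm}\label{main}
Let $X$ be a $\CAT(0)$ cube complex of bounded degree whose $1$-skeleton is Gromov hyperbolic. Then there are a $\CAT(0)$ cube complex $Y\supset X$ of bounded degree and a metric $g$ on $Y$ with the following properties.
\begin{enumerate}
\item The inclusion is isometric on $1$-skeleta, and $Y$ lies in a bounded neighborhood of $X$.
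\item The action of $\Aut(X)$ extends to an action on $Y$ by automorphisms that preserve $g$.
\item With respect to $g$, the cubes of $Y$ are compact convex hyperbolic polytopes, of finitely many isometry types.
\item $(Y,g)$ is a proper $\CAT(-1)$ space.
\end{enumerate}
\end{thm}

\begin{rem}
For any $\lambda>1$ we can arrange that a constant multiple of $g$ is $\lambda$-bi-Lipschitz to the standard $\CAT(0)$ metric of $Y$. No group action is assumed in the theorem, and Agol's theorem on virtual specialness \cite{A} is not used.
\end{rem}

For groups we obtain:

\begin{cor}[Cubulated groups]\label{groups}
A cubulated group is $\CAT(-1)$ if and only if it is hyperbolic.
\end{cor}

Together with known cubulation theorems this gives:

\begin{cor}[Examples]\label{examples}
The following groups are $\CAT(-1)$.
\begin{enumerate}
\item Groups with a finite $C'(1/6)$ or $C'(1/4)$--$T(4)$ presentation.
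\item Hyperbolic groups of the form $F\rtimes\Z$, with $F$ free of finite rank.
\item Random groups at density less than $1/6$, with overwhelming probability.
\item Hyperbolic virtually compact special groups. These include the finitely generated one-relator groups with torsion and the hyperbolic groups with a quasiconvex hierarchy.
\end{enumerate}
\end{cor}

\subsection{Links with empty squares}

The links of $Y$ may still have empty squares, and some of their edges are shorter than $\pi/2$. Thus neither Gromov's criterion nor Moussong's lemma applies to them, and we need a new criterion.

Let $L$ be a finite simplicial complex, and let a number $a_{ij}$ close to $0$ be given for each edge $ij$. We realize each simplex of $L$ as the spherical simplex spanned by unit vectors $e_i$ with $\langle e_i,e_j\rangle=a_{ij}$. The resulting complex is denoted by $L(a)$. The edge $ij$ has length $\arccos a_{ij}$.

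A real function $c$ on the edges of $L$ is {\it admissible} if, for each empty square, $c\ge 0$ on all four edges and $c>0$ on at least one of them. There is no condition on the other edges.

\begin{thm}\label{perturb}
Let $L$ be a finite flag complex, $c$ an admissible function, and $A>0$. Then there is $\e_0>0$ such that $L(a)$ is $\CAT(1)$ whenever $0<\e<\e_0$ and
\begin{equation}\label{close}
|a_{ij}+\e c_{ij}|\le A\e^2\qquad\text{for every edge } ij.
\end{equation}
\end{thm}

\section{Proof of Theorem \ref{main}}

In this section we assume Theorem \ref{perturb}, which is proved in Section \ref{sec:links}.

\subsection{Geometric idea}

Suppose first that we keep $X$ and try to shear its cubes. An empty square in a link corresponds to a flat $2\times2$ block, and we would like to widen one of the four angles at its center. But if one corner of a parallelogram is widened, then the two adjacent corners are narrowed, and they may be at the centers of other blocks. Nothing in $X$ tells us which corner to favor.

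The enlargement supplies this information. We allow two disjoint hyperplanes to pass through each other if they are close. This creates a new square. One of its corners lies between the two hyperplanes, and we widen this corner and the opposite one. The two narrowed corners turn out to be harmless, since they never occur in an empty square of a link. On the other hand, by hyperbolicity every empty square contains a widened corner.

It remains to realize these angles by hyperbolic polytopes that agree on common faces. We derive all the polytopes, through the Klein model, from one function $q$ on $Y$ that is quadratic on each cube. The shear changes angles by an amount of order $\e$, while the curvature of the cubes changes them only by an amount of order $\e^2$.

\subsection{The complex $Y$}

Distances in $X$ are measured in the $1$-skeleton. Each hyperplane divides the vertex set into two {\it halfspaces} $h$ and $h^*$, and we call $\{h,h^*\}$ a {\it wall}. For two distinct walls, at most one of the sets $h\cap k$, $h\cap k^*$, $h^*\cap k$, $h^*\cap k^*$ is empty. If none is empty, the walls {\it cross}.

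We use the following standard facts \cite{Sa,Ro,Ch}.
\begin{itemize}
\item Halfspaces are convex, and at most $n=\dim X$ walls cross pairwise.
\item Finitely many pairwise intersecting convex sets have a common vertex (the Helly property).
\item If $K$ is convex and $x$ is a vertex, then $d(x,K)$ is the number of walls separating $x$ from $K$. For each $y\in K$, the vertex of $K$ nearest to $x$ lies on a geodesic from $x$ to $y$.
\end{itemize}

Choose $\delta$ such that geodesic triangles in the $1$-skeleton are $\delta$-slim, and fix an integer $D\ge2$ with $D>4\delta$. Two halfspaces $h,k$ are {\it far} if $d(h,k)\ge D$, and {\it near} otherwise. Note that $h$ and $h^*$ are near.

Write $h\prec k$ if $h$ and $k^*$ are far. This implies $h\subsetneq k$. If $h\prec k\prec m$, then $d(h,m^*)\ge d(k,m^*)\ge D$, so $\prec$ is a strict partial order. It is reversed by $*$, and $h$ is not comparable with $h^*$. We let $Y$ be the cube complex dual to this ordered set in the sense of Sageev and Roller \cite{Sa,Ro}. Passing to a dual complex in which more walls cross is a familiar device, cf.~\cite{HrW}.

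Explicitly, a vertex of $Y$ is a family $v$ of halfspaces such that
\begin{enumerate}
\item[(i)] $v$ contains exactly one halfspace of each wall,
\item[(ii)] any two members of $v$ are near,
\item[(iii)] each vertex of $X$ lies in all but finitely many members of $v$.
\end{enumerate}
Let $L_v$ be the following flag complex. Its vertices are the halfspaces $h\notin v$ that are near to every member of $v$, and two of them are adjacent if they are near. If $\sigma$ is a simplex of $L_v$, we may replace $h^*$ by $h$ for all $h$ in any subset of $\sigma$. The families so obtained are the vertices of a cube $Q(v,\sigma)$ of $Y$.

By the theorem of Sageev and Roller, $Y$ is a $\CAT(0)$ cube complex, the link of $v$ is $L_v$, and the distance between two vertices in the $1$-skeleton is the number of walls on which they differ.

For a vertex $x$ of $X$, let $v_x$ be the family of halfspaces that contain $x$. The map $x\mapsto v_x$ embeds $X$ as a subcomplex of $Y$, isometrically on $1$-skeleta. The group $\Aut(X)$ permutes the halfspaces and preserves nearness, so it acts on $Y$.

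Let $W(x)$ be the set of walls dual to edges in the ball of radius $nD$ about $x$. Since $X$ has bounded degree, there is $N$ with $|W(x)|\le N$ for all $x$.

\begin{lem}\label{bounded}
For each vertex $v$ of $Y$ there is a vertex $x$ of $X$ such that:
\begin{enumerate}
\item $v$ and $v_x$ differ only on walls in $W(x)$;
\item if two members of $v$ are disjoint, then both of their walls are in $W(x)$.
\end{enumerate}
In particular, $Y$ lies in a bounded neighborhood of $X$ and has bounded degree.
\end{lem}

\begin{proof}
For a halfspace $h$, let $K_h$ be the intersection of all halfspaces that contain the $D$-neighborhood of $h$. It is convex. We claim that
\begin{equation}\label{hull}
d(y,h)\le nD\qquad\text{for all } y\in K_h.
\end{equation}
Consider the halfspaces that contain $y$ and are disjoint from $h$. There are $d(y,h)$ of them, and any two are nested or have crossing walls. Each of them meets the $D$-neighborhood of $h$, because $y\in K_h$. Applying this to the smallest member of a chain, we see that chains have at most $D$ members. Antichains have at most $n$ members. This proves \eqref{hull}.

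Fix a vertex $x_0$ of $X$. By (ii), the sets $K_h$ with $h\in v$ intersect pairwise. Let $K$ be the intersection of the $K_h$ over the finitely many $h\in v$ that do not contain $x_0$. It is non-empty by the Helly property. Let $x$ be the vertex of $K$ nearest to $x_0$. If $k\in v$ contains $x_0$, then $K_k$ contains $x_0$ and, again by the Helly property, a vertex of $K$. Hence it contains $x$. By \eqref{hull} we conclude that $d(x,h)\le nD$ for all $h\in v$.

If $k\in v$ does not contain $x$, then a shortest path from $x$ to $k$ crosses the wall of $k$. This proves (1). Suppose that $h,k\in v$ are disjoint, say with $x\notin k$. If $x\notin h$, then (1) applies to both. If $x\in h$, then the path from $x$ to $k$ also crosses the wall of $h$. This proves (2).

By (1) we have $d(v,v_x)\le N$, and each $x$ serves at most $2^N$ vertices $v$. The vertices of $X$ that serve two adjacent vertices of $Y$ are at most $2N+1$ apart. The last assertion follows.
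\end{proof}

For an edge $hk$ of $L_v$ we put
\[
c_{hk}=\begin{cases}
\phantom{-}1&\text{if } h\cap k=\emptyset \text{ or } h^*\cap k^*=\emptyset,\\
-1&\text{if } h\subset k \text{ or } k\subset h,\\
\phantom{-}0&\text{if the walls of $h$ and $k$ cross in $X$.}
\end{cases}
\]
The next lemma is the only place where hyperbolicity is used.

\begin{lem}\label{admissible}
For each vertex $v$ of $Y$, the function $c$ is admissible on $L_v$.
\end{lem}

\begin{proof}
Let $h,k,h',k'$ be the consecutive vertices of an empty square. Thus $h,h'$ are far, $k,k'$ are far, and the other four pairs are near.

If $h\subset k$, then $d(h,k')\ge d(k,k')\ge D$, a contradiction. By symmetry no edge of the square joins nested halfspaces, so $c\ge0$ on all four edges.

Suppose that $c=0$ on all four edges. Then we can choose vertices in $h\cap k$, $k\cap h'$, $h'\cap k'$ and $k'\cap h$. By convexity they are the corners of a geodesic quadrilateral whose sides lie in $k,h',k',h$. Each side is in the closed $2\delta$-neighborhood of the union of the other three. Since $d(k,k')>2\delta$, the side in $k$ is covered by the closed $2\delta$-neighborhoods of the sides in $h$ and $h'$. It is connected and meets both neighborhoods, so one of its points lies in both. Hence $d(h,h')\le4\delta<D$, a contradiction.
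\end{proof}

\subsection{Metric construction}

For a halfspace $h$, let $u_h:Y\to[0,1]$ be the function that is affine on each cube, equals $1$ at the vertices $v$ with $h\in v$, and equals $0$ at the other vertices. Then $u_{h^*}=1-u_h$. We define
\[
\Phi_0=\sum_{\{h,h^*\}}u_hu_{h^*},\qquad
\Phi_1=\sum_{\substack{\{h,k\}\\ h\cap k=\emptyset,\ k\ne h^*}}u_hu_k,
\]
where both sums are over unordered pairs. For $\e>0$ we put
\begin{equation}\label{q}
q=1+\e^2\Phi_0+2\e^3\Phi_1 .
\end{equation}

On the cube $Q(v,\sigma)$ we use the coordinates $t_h=u_h$, $h\in\sigma$, which vanish at $v$.

\begin{lem}\label{poly}
On each cube, only finitely many terms of $\Phi_0$ and $\Phi_1$ are non-zero. On $Q(v,\sigma)$ we have
\[
\Phi_0=\sum_{h\in\sigma}t_h(1-t_h),\qquad
\Phi_1=b+\sum_{h\in\sigma}b_ht_h+\sum_{\{h,k\}\subset\sigma}c_{hk}t_ht_k,
\]
where $b$ and the $b_h$ are integers of absolute value at most $N^2$.
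\end{lem}

\begin{proof}
The formula for $\Phi_0$ is clear. If a term $u_hu_k$ of $\Phi_1$ is non-zero somewhere on a cube, then it is non-zero at a vertex of that cube, since $h$ and $k$ belong to different walls. By Lemma \ref{bounded}(2), at most $N^2$ terms are non-zero at any vertex. Hence the sum is finite on each cube, and its values at vertices are integers in $[0,N^2]$.

Each term is affine in each variable and has degree at most $2$. Thus $b$ is the value of $\Phi_1$ at $v$, and $b_h$ is a difference of its values at two vertices. Finally, take distinct $h,k\in\sigma$. If their walls cross, no term involves both. Otherwise exactly one term does. It is
\[
t_ht_k,\qquad (1-t_h)(1-t_k),\qquad t_h(1-t_k)\qquad\text{or}\qquad(1-t_h)t_k,
\]
according as $h\cap k$, $h^*\cap k^*$, $h\cap k^*$ or $h^*\cap k$ is empty. In each case the coefficient of $t_ht_k$ is $c_{hk}$.
\end{proof}

In particular $q$ is a continuous $\Aut(X)$-invariant function on $Y$, and $q\ge1$. On each cube we define
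\begin{equation}\label{metric}
g=-\frac{\nabla^2q}{2q}+\frac{dq\otimes dq}{4q^2},
\end{equation}
where $\nabla^2$ is the Hessian with respect to the affine structure of the cube.

\subsection{Properties of $g$}

\begin{prop}\label{properties}
There is $A>0$ such that the following hold for all sufficiently small $\e>0$.
\begin{enumerate}
\item With the metric $g$, each cube is a compact convex polytope in hyperbolic space of curvature $-1$. Only finitely many isometry types occur.
\item The metric of a cube restricts to the metric of each of its faces, and $\Aut(X)$ preserves $g$.
\item On $Q(v,\sigma)$, with $\partial_h=\partial/\partial t_h$ and $h\ne k$, we have
\[
|\e^{-2}g(\partial_h,\partial_h)-1|\le A\e^2,\qquad
|\e^{-2}g(\partial_h,\partial_k)+\e c_{hk}|\le A\e^2 .
\]
\item The link of $v$ with respect to $g$ is $L_v(a)$, where $|a_{hk}+\e c_{hk}|\le A\e^2$ for every edge $hk$.
\end{enumerate}
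\end{prop}

\begin{proof}
By Lemma \ref{bounded} the dimension of $Y$ is finite. By Lemma \ref{poly}, only finitely many polynomials occur as restrictions of $\Phi_0$ and $\Phi_1$ to cubes. Hence all the estimates below are uniform. The same lemma gives
\begin{equation}\label{hess}
-\tfrac12\partial_h^2q=\e^2,\qquad -\tfrac12\partial_h\partial_kq=-\e^3c_{hk}\quad(h\ne k).
\end{equation}

(1) If $\e\dim Y<1$, then $\nabla^2q$ is negative definite by \eqref{hess}. Since $q$ is positive on the cube, there are affine coordinates $z$ in which $q=q_0(1-|z|^2)$ with $q_0>0$. In these coordinates the cube is a compact convex polytope in the open unit ball, and \eqref{metric} reads
\[
g=\frac{|dz|^2}{1-|z|^2}+\frac{(z\cdot dz)^2}{(1-|z|^2)^2}.
\]
This is the Klein model of hyperbolic space, whose geodesics are straight lines. So the cube is a convex hyperbolic polytope, with the same faces. Its isometry type is determined by the polynomial $q$.

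(2) The formula \eqref{metric} commutes with restriction to affine subspaces, and $q$ is a globally defined invariant function.

(3) We have $q=1+O(\e^2)$ and $dq\otimes dq=O(\e^4)$. Substitute these and \eqref{hess} in \eqref{metric}.

(4) The tangent cone of $Q(v,\sigma)$ at $v$ is spanned by the vectors $\partial_h$, $h\in\sigma$. So the link is $L_v(a)$, where $a_{hk}$ is the cosine of the angle between $\partial_h$ and $\partial_k$. The estimate follows from (3), after enlarging $A$.
\end{proof}

\begin{ex}[The line]
Let $X=\R$, with vertex set $\Z$, and take $D=3$. Then consecutive walls cross in $Y$, and $Y$ is a staircase of squares. One of these squares has the vertices $v_{-1},v_0,v_1$ and a new vertex, which contains the two disjoint halfspaces $\{x\le-1\}$ and $\{x\ge1\}$. The function $\Phi_1$ equals $1$ at the new vertex and $0$ at the other three. Up to $O(\e^2)$, the angle is $\pi/2+\e$ at $v_0$ and at the new vertex, and it is $\pi/2-\e$ at $v_{\pm1}$.
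\end{ex}

\subsection{Proof of Theorem \ref{main} and the corollaries}

\begin{proof}[Proof of Theorem \ref{main}]
{\it Step 1}. We take the complex $Y$ constructed above. It has bounded degree and satisfies (1) by Lemma \ref{bounded}. For small $\e$, the metric $g$ satisfies (2) and (3) by Proposition \ref{properties}.

{\it Step 2}. Since $Y$ has bounded degree and $c$ takes only three values, the pairs $(L_v,c)$ fall into finitely many isomorphism types. In each of them $L_v$ is a finite flag complex, and $c$ is admissible by Lemma \ref{admissible}. We apply Theorem \ref{perturb} to each type, with the constant $A$ of Proposition \ref{properties}. By Proposition \ref{properties}(4), all vertex links of $(Y,g)$ are $\CAT(1)$ once $\e$ is small enough.

{\it Step 3}. The complex $Y$ is simply connected, so $(Y,g)$ is $\CAT(-1)$ by Theorem \ref{link}(1). By Proposition \ref{properties}(3), the metric $\e^{-2}g$ is bi-Lipschitz to the standard metric of $Y$, with a constant that tends to $1$ as $\e\to0$. In particular $(Y,g)$ is proper. This proves (4).
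\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
A $\CAT(-1)$ group is hyperbolic. Conversely, let a hyperbolic group $G$ act geometrically on a $\CAT(0)$ cube complex $X$. Then $X$ has bounded degree, and its $1$-skeleton is quasi-isometric to $G$, hence hyperbolic. So Theorem \ref{main} applies. Since $Y$ is locally finite and lies in a bounded neighborhood of $X$, the action of $G$ on $(Y,g)$ is geometric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
The groups in (1), (2) and (3) are hyperbolic, and they are cubulated by \cite{W1}, \cite{HaW} and \cite{OW}, respectively. A hyperbolic group with a cubulated subgroup of finite index is itself cubulated \cite{BW,W2}, which covers (4). The two classes named in (4) are virtually compact special by \cite{W2}. Now apply Corollary \ref{groups}.
\end{proof}

\section{Proof of Theorem \ref{perturb}}\label{sec:links}

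Gromov's proof of Theorem \ref{link}(3) rests on the fact that a geodesic needs time $\pi$ to pass through the open star of a vertex. We compute the first-order change in this time. Throughout, $j\sim i$ means that $ij$ is an edge.

We argue by induction on $\dim L$. If $L$ has no edges, there is nothing to prove. Suppose that the theorem fails for $L$, $c$ and $A$. Then there are $\e_\nu\to0$ and $a^\nu$ satisfying \eqref{close} with $\e=\e_\nu$, such that $L_\nu=L(a^\nu)$ is not $\CAT(1)$. We pass to subsequences freely.

\subsection{Short circles and their limit}

The link of a vertex $i$ of $L$ is a flag complex of smaller dimension. It is a full subcomplex of $L$, so the restriction of $c$ to it is admissible. Its metric as a link in $L(a)$ is given by the numbers
\[
\frac{a_{jk}-a_{ij}a_{ik}}{\sqrt{(1-a_{ij}^2)(1-a_{ik}^2)}}=a_{jk}+O(\e^2),
\]
which satisfy \eqref{close} with a larger constant. By induction, all vertex links of $L_\nu$ are $\CAT(1)$ for large $\nu$. By Theorem \ref{link}(2), $L_\nu$ contains an isometrically embedded circle of length
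\begin{equation}\label{short}
\ell_\nu<2\pi .
\end{equation}
We parametrize it by arc length as an $\ell_\nu$-periodic map $\gamma_\nu:\R\to L_\nu$.

A point of $L_\nu$ is a unit vector $\sum x_ie_i$, where $x_i\ge0$ and the indices with $x_i>0$ span a simplex. Let $x_i^\nu(t)$ be the coordinates of $\gamma_\nu(t)$. The map $x\mapsto x/(\sum x_i^2)^{1/2}$ from $L_\nu$ to $L(0)$ is bi-Lipschitz, with a constant that tends to $1$. By the Arzel\`a--Ascoli theorem we may assume that $\ell_\nu\to\ell\le2\pi$ and that each $x_i^\nu$ converges locally uniformly to a function $x_i$. These functions are the coordinates of a curve $\gamma:\R\to L(0)$, and
\begin{equation}\label{limit}
d(\gamma(s),\gamma(t))=\lim_{\nu\to\infty}d(\gamma_\nu(s),\gamma_\nu(t))\qquad\text{for all } s,t.
\end{equation}

\subsection{The time spent in a star}

\begin{lem}\label{time}
Suppose that $x_i(t_0)>0$. Then the component of $\{x_i>0\}$ that contains $t_0$ is an interval $(s,s+\pi)$. Along a subsequence, the component $I_\nu$ of $\{x_i^\nu>0\}$ that contains $t_0$ has length
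\[
|I_\nu|=\pi+\frac{\e_\nu}{\rho}\sum_{j\sim i}c_{ij}\bigl(x_j(s)+x_j(s+\pi)\bigr)+o(\e_\nu)
\]
for some constant $\rho>0$.
\end{lem}

\begin{proof}
Put
\[
y_\nu=x_i^\nu+\sum_{j\sim i}a^\nu_{ij}x_j^\nu .
\]
While $\gamma_\nu$ is in a simplex that contains $i$, we have $y_\nu=\langle\gamma_\nu,e_i\rangle$.

We first show that $y_\nu''+y_\nu=0$ on $I_\nu$. The geodesic $\gamma_\nu$ is locally a finite union of great circle arcs, each in a simplex \cite[I.7.29]{BH}, and the equation holds on each arc. Let $p$ be a break point at a time in $I_\nu$, and let $\tau$ be the smallest simplex containing $p$. Then $i\in\tau$. Moving $p$ within $\tau$ cannot shorten the curve, so the incoming and outgoing velocities have the same orthogonal projection to $T_p\tau$. On both sides of $p$, the gradient of $\langle\,\cdot\,,e_i\rangle$ at $p$ is $e_i-\langle p,e_i\rangle p$, which lies in $T_p\tau$. Hence $y_\nu'$ is continuous at the break point, and the equation holds on all of $I_\nu$.

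Since $y_\nu(t_0)\to x_i(t_0)>0$, for large $\nu$ we can write
\[
y_\nu(t)=\rho_\nu\sin(t-s_\nu)\qquad\text{on the closure of } I_\nu,
\]
with $0<\rho_\nu\le1$ and $s_\nu<t_0<s_\nu+\pi$. We may assume that $\rho_\nu\to\rho>0$ and $s_\nu\to s$.

There is a constant $C$ with $|y_\nu-x_i^\nu|\le C\e_\nu$. Thus $y_\nu\ge-C\e_\nu$ on $I_\nu$, and $|y_\nu|\le C\e_\nu$ at an endpoint of $I_\nu$. It follows that $I_\nu$ is a bounded interval $(\alpha_\nu,\beta_\nu)$, with
\[
\alpha_\nu=s_\nu+O(\e_\nu),\qquad \beta_\nu=s_\nu+\pi+O(\e_\nu).
\]
In the limit, $x_i(t)=\rho\sin(t-s)$ on $[s,s+\pi]$. This is the first assertion.

At $\beta_\nu$ we have $x_i^\nu=0$, and so \eqref{close} gives
\[
\rho_\nu\sin(\beta_\nu-s_\nu)=\sum_{j\sim i}a^\nu_{ij}x_j^\nu(\beta_\nu)
=-\e_\nu\sum_{j\sim i}c_{ij}x_j(s+\pi)+o(\e_\nu).
\]
Therefore
\[
\beta_\nu=s_\nu+\pi+\frac{\e_\nu}{\rho}\sum_{j\sim i}c_{ij}x_j(s+\pi)+o(\e_\nu).
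\]
In the same way,
\[
\alpha_\nu=s_\nu-\frac{\e_\nu}{\rho}\sum_{j\sim i}c_{ij}x_j(s)+o(\e_\nu).
\]
Subtracting gives the formula for $|I_\nu|$.
\end{proof}

\subsection{End of the proof}

{\it Step 1}. We show that $\gamma$ is an isometrically embedded circle of length $2\pi$.

Since $\sum x_i^2=1$, Lemma \ref{time} applies to some $i$. The interval $I_\nu$ is a bounded component of an $\ell_\nu$-periodic open set, so it embeds in $\R/\ell_\nu\Z$. Hence $\ell\ge\pi$. By \eqref{limit}, $\gamma$ is an isometrically embedded circle of length $\ell$. The complex $L(0)$ is $\CAT(1)$ by Theorem \ref{link}(3), so $\ell\ge 2\pi$. Thus $\ell=2\pi$.

{\it Step 2}. Let $S$ be the set of vertices $i$ with $x_i\not\equiv0$. For $i\in S$ put $U_i=\{x_i>0\}\subset\R/2\pi\Z$. Distinct vertices $i,j\in S$ are adjacent if $U_i\cap U_j\ne\emptyset$. We show that for each $i\in S$ there is $i'\in S\setminus\{i\}$ that is not adjacent to $i$.

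Suppose not. Since $L$ is flag, each point of $\gamma$ then lies in a simplex containing $i$. So every point of $\gamma$ is within $\pi/2$ of the vertex $i$, and for $t\in U_i$ the distance is less than $\pi/2$. This gives $d(\gamma(t),\gamma(t+\pi))<\pi$, contrary to Step 1.

Choose such an $i'$ for each $i\in S$. The sets $U_i$ and $U_{i'}$ are disjoint, and each contains an open half circle by Lemma \ref{time}. Hence they are opposite open half circles.

{\it Step 3}. Fix $i\in S$, and write $U_i=(s,s+\pi)$. Put
\[
w_j=x_j(s)+x_j(s+\pi),\qquad J=\{j: w_j>0\}.
\]
The set $J$ is non-empty, and it contains neither $i$ nor $i'$. If $j\in J$, then the half circle $U_j$ contains one of the points $s$, $s+\pi$, and $U_{j'}$ contains the other. Hence $j'\in J$, and each of $U_j$, $U_{j'}$ meets both $U_i$ and $U_{i'}$. It follows that $i,j,i',j'$ is an empty square.

By admissibility, $c_{ij}\ge0$ and $c_{i'j}\ge0$ for every $j\in J$, and at least one of these numbers is positive.

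{\it Step 4}. We apply Lemma \ref{time} to $i$ and to $i'$, and obtain intervals $I_\nu$, $I'_\nu$ and constants $\rho,\rho'>0$. Since $i$ and $i'$ are not adjacent, the images of the two intervals in $\R/\ell_\nu\Z$ are disjoint. Therefore
\[
\ell_\nu\ \ge\ |I_\nu|+|I'_\nu|
=2\pi+\e_\nu\sum_{j\in J}w_j\Bigl(\frac{c_{ij}}{\rho}+\frac{c_{i'j}}{\rho'}\Bigr)+o(\e_\nu).
\]
The sum is positive by Step 3. So $\ell_\nu>2\pi$ for large $\nu$, which contradicts \eqref{short}. This completes the proof of Theorem \ref{perturb}, and with it the proof of Theorem \ref{main}. \qed

\section{Questions}

\subsection{Riemannian metrics}

The space $(Y,g)$ is singular. We do not know whether every cubulated hyperbolic group acts convex cocompactly on a Hadamard manifold of negative curvature. One could try to thicken $Y$ to a manifold with convex boundary. The difficulty is to smooth the metric near the vertices while keeping the small gain of angle provided by Lemma \ref{admissible}.

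\subsection{Cusps}

Suppose that a cubulated group is hyperbolic relative to a family of subgroups. Does it act geometrically finitely on a proper $\CAT(-1)$ space, with these subgroups as the maximal parabolic subgroups? It is natural to attach warped cusps over the peripheral subcomplexes, as in \cite{FS}. However, the peripheral flats give empty squares on which $c$ vanishes, and Theorem \ref{perturb} does not apply to them.

\end{document}
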